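\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\A}{\mathbb A}\newcommand{\V}{\mathbb V}
\newcommand{\g}{\mathfrak g}\newcommand{\cO}{\mathcal O}\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}\newcommand{\sS}{\mathscr S}\newcommand{\bG}{\mathbf G}
\newcommand{\ad}{\mathrm{ad}}\newcommand{\dR}{\mathrm{dR}}\newcommand{\cris}{\mathrm{cris}}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\GL}{GL}

\title{Integral points on subvarieties of exceptional Shimura varieties}
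\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every surface in a Shimura variety of neat level has finitely many integral points over every number field. For Shimura varieties of abelian type this follows from Faltings' theorem, and our contribution is the exceptional case, where no moduli interpretation is known. More generally, integral points are not Zariski dense on Hodge generic subvarieties of small dimension: up to $6$ in type $E_6$ and up to $11$ in type $E_7$. No assumption is made on the Galois representations attached to the points.
\end{abstract}

\section{Introduction}

Our starting point is a special case of Lang's conjecture on hyperbolic varieties:
\vskip1em
\textit{Does a Shimura variety $S_K(G,X)$ of neat level have only finitely many integral points over every number field?}
\vskip1em

For $\mathcal A_g$ this is the Shafarevich conjecture, proved by Faltings \cite{Fal}. His theorem settles the question whenever the adjoint datum is of abelian type \cite{Ull}. The remaining $\Q$-simple adjoint data have type $E_6$, $E_7$, or $D_n$ (mixed or trialitarian). We call all of them \emph{exceptional}.

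Bakker, Shankar and Tsimerman \cite{BST} constructed integral canonical models of exceptional Shimura varieties at almost all primes, and showed that their points over finite fields behave in several ways like abelian varieties. Here we study the points of these models over rings of integers. We do not answer the question for an exceptional Shimura variety itself. We answer it for all subvarieties of dimension two, and prove non-density in a larger range of dimensions.

\subsection{Main results}

A set $\Sigma\subset Y(F)$ of points of a variety over a number field is \emph{integral} if it lies in $\mathcal Y(\cO_F[1/N])$ for some $N$ and some finite type model $\mathcal Y$ of $Y$. If $Y$ is proper, then $Y(F)$ is integral.

\begin{theorem}\label{surfaces}
Let $S$ be any Shimura variety of neat level, $F$ a number field containing the reflex field, and $Y\subset S_F$ a closed subvariety of dimension at most $2$. Then every integral subset of $Y(F)$ is finite.
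\end{theorem}

We deduce this from a more precise statement. For an exceptional datum $(G,X)$, let $c(G,X)$ be the sum of the following numbers over the noncompact simple factors of $G_\R$:
\[
\begin{array}{c|cccc}
\text{factor}&\mathfrak{so}(2,2n-2),\ n\ge4&\mathfrak{so}^*(2n),\ n\ge5&\mathfrak e_{6(-14)}&\mathfrak e_{7(-25)}\\ \hline
\text{dimension of the domain}&2n-2&n(n-1)/2&16&27\\
c&2&n-1&6&11
\end{array}
\]
A subvariety is \emph{Hodge generic} if it contains a complex point with Mumford--Tate group $G$.

\begin{theorem}\label{main}
Let $S=S_K(G,X)$ be an exceptional Shimura variety of neat level. Let $Y\subset S_F$ be a geometrically irreducible Hodge generic closed subvariety with $0<\dim Y\le c(G,X)$. Then no integral subset of $Y(F)$ is Zariski dense in $Y$.
\end{theorem}

\subsubsection{An application}
Theorem \ref{surfaces} immediately gives the following case of the Bombieri--Lang conjecture.

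\begin{corollary}
A projective surface over a number field which admits a finite morphism to a Shimura variety of neat level has finitely many rational points over every number field.
\end{corollary}

For example, this applies to smooth complete intersection surfaces in a component of a compact exceptional Shimura variety. Such a surface has the same fundamental group as the component, so none of its finite \'etale covers maps nontrivially to an abelian variety.

\subsection{An outline of the proof}
We follow the $p$-adic strategy of Lawrence and Venkatesh \cite{LV}. Points with a given Galois representation have $p$-adic periods in a single orbit of the centralizer of crystalline Frobenius. By Ax--Schanuel, they are not dense in $Y$ if this orbit has codimension at least $\dim Y$. The difficulty is that the representation might fail to be semisimple or have small image, and for small image the orbit can be open. There are three steps.
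\begin{enumerate}
\item The representations are semisimple, and Galois invariants in the adjoint representation are spanned by Hodge classes. We prove this by running the isogeny argument of Tate and Faltings inside a Hecke orbit.
\item A computation with roots shows that the orbit has codimension at least $c(G,X)$, unless the monodromy in some simple factor is one of four small groups.
\item In these four cases the point comes from an abelian variety. A theorem of Wintenberger then shows that all points with the same Galois representations carry a Hodge class of bounded norm.
\end{enumerate}

\subsection{Comparison with past work}
For curves, Theorem \ref{surfaces} follows from the theorems of Siegel and Faltings. For general Shimura varieties, Ullmo and Yafaev \cite{UY} and Liu \cite{Liu} proved ``all or nothing'' alternatives. Ellenberg--Lawrence--Venkatesh \cite{ELV} and Brunebarbe--Maculan \cite{BM} proved subpolynomial bounds for the number of integral points of bounded height, the latter on all varieties with large fundamental group. The non-density theorem of \cite{LV} is proved for geometric families under numerical conditions on the Hodge numbers, and does not apply here.

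Step 1 is a number field counterpart of the proof of Frobenius semisimplicity in \cite[Theorem 1.4]{BST}. The use of $p$-adic Hodge theory to control heights under isogeny goes back to Faltings. It was developed for motives by Kato \cite{Kato} and Koshikawa \cite{Kos}, and for Shimura varieties by Pila, Shankar and Tsimerman \cite{PST}. The statement proved in Step 1 is a form of the Tate hypothesis considered by Richard and Yafaev \cite{RY}. We depend throughout on the compatibility theorems of Klevdal--Patrikis \cite{KP} and Huryn--Kedlaya--Klevdal--Patrikis \cite{HKKP}.

\subsection{Outline}
Section \ref{setup} collects known facts about the Galois representations attached to points. Sections \ref{heights}, \ref{orbits} and \ref{smallsec} carry out the three steps. Theorems \ref{main} and \ref{surfaces} are proved in Section \ref{proofs}.

\subsection{Notation}
Number fields are subfields of $\overline\Q\subset\C$. The notation $W^H$ means invariants, and $Z_G(H)$ is a centralizer. Images of integral sets under morphisms are integral. By the Chevalley--Weil theorem, so are preimages under finite \'etale maps, after a finite extension of $F$. We may therefore shrink the level whenever convenient.

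\section{Galois representations attached to points}\label{setup}

Let $(G,X)$ be a Shimura datum with $G$ adjoint, and let $K=\prod K_\ell$ be neat. Put $S=S_K(G,X)$ and $d=\dim S$, and let $[\mu]$ be the conjugacy class of Hodge cocharacters. Let $\g=\Lie G$, with Killing form $B$. Fix a lattice in $\g$ on which $B$ is integral and whose profinite completion is stable under $K$.

We obtain a $\Z$-variation of Hodge structure $\V$ of types $(-1,1),(0,0),(1,-1)$, \'etale local systems $\V_\ell\subset V_\ell=\V_\ell\otimes\Q$, and a filtered flat bundle $V_\dR$ with $\mathrm{gr}^{-1}V_\dR=T_S$. Write $\omega$ for the canonical bundle of $S$.

Let $y\in S(F)$, and choose a lift $\tilde y=[h,a]$ to infinite level. When discussing a single point we conjugate $K$ so that $a=1$. The rule $\sigma\tilde y=\tilde y\,\rho_y(\sigma)$ defines a homomorphism $\rho_y:\Gal_F\to K$. The fiber $V_{y,\ell}$ is $\g_{\Q_\ell}$, with $\Gal_F$ acting through $\rho_{y,\ell}$. We write
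\begin{itemize}
\item $H_{y,\ell}\subset G_{\Q_\ell}$ for the Zariski closure of the image of $\rho_{y,\ell}$;
\item $M_y\subset G$ for the Mumford--Tate group of $h$, and $Z_y=Z_G(M_y)$.
\end{itemize}
The group $Z_y(\R)$ is compact, and $\Lie Z_y$ is the space of Hodge classes in $\V_y\otimes\Q$. By functoriality of canonical models, $\rho_y$ takes values in $M_y(\A_f)$ after a finite extension of $F$.

\subsection{Hodge--Tate theory}\label{HT}
The following facts are due to Liu--Zhu \cite{LZ} and Diao--Lan--Liu--Zhu \cite{DLLZ}. For the statement at the boundary see \cite[\S4.4.38]{BP} and \cite[\S4.2]{RC}.

The representation $\rho_{y,\ell}$ is de Rham at every place above $\ell$. For each embedding $\tau:F\to\overline\Q_\ell$, its Hodge--Tate cocharacter $\mu_\tau$ is a cocharacter of $H_{y,\ell}$ over $\C_\ell$ which lies in the class $\tau[\mu]$. The same holds for the Shimura datum defined by $M_y$. We normalize $\mu_\tau$ to have weight $1$ on the summand $T_yS\otimes_\tau\C_\ell(1)$ of $V_{y,\ell}\otimes\C_\ell$. The top exterior power of this summand gives an inclusion
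\begin{equation}\label{HTline}
\omega_y^{-1}\otimes_\tau\C_\ell(d)\hookrightarrow\textstyle\bigwedge^dV_{y,\ell}\otimes\C_\ell,
\end{equation}
which is compatible with Hecke correspondences. These inclusions are the fibers of an inclusion of a subbundle on the pro-Kummer-\'etale site of a smooth projective toroidal compactification, where $\omega$ is extended as the log canonical bundle.

Through \eqref{HTline}, the lattice $\V_{y,\ell}$ defines a norm on $\omega_y^{-1}$, which we call the \emph{Hodge--Tate norm}. The compactification is quasi-compact. So at each fixed finite place, the ratio of this norm to a model norm on the log canonical bundle is bounded above and below, independently of $y$.

\subsection{Compatibility}\label{compat}
Suppose $(G,X)$ is exceptional, so that $G$ is $\Q$-simple of real rank at least $2$. Let $\sS$ be the model of \cite{BST} over $\cO_F[1/N]$. After enlarging $F$ and $N$, the following hold.
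\begin{enumerate}
\item Each $V_\ell$ extends to $\sS[1/\ell]$. The characteristic polynomial of Frobenius at a closed point has rational coefficients and is independent of $\ell$ \cite{KP}.
\item At a place $v$ above $p\nmid N$, the local system $V_p$ is crystalline on the rigid generic fiber of $\sS_{\cO_v}$. The associated filtered $F$-isocrystal has underlying filtered flat bundle $V_\dR$, compatibly with Lie brackets. Its linearized Frobenius has the characteristic polynomial in (1). This is \cite[Theorem 1.1]{HKKP}, which builds on the appendix of Esnault and Groechenig to \cite{PST}.
\end{enumerate}
The simple factors of $\g_{\overline\Q_\ell}$ give geometrically irreducible local systems with trivial determinant, and they remain so on almost all special fibers. By Lafforgue's theorem \cite[VII.7]{Laf} they are pure of weight $0$ there. Hence each $y\in S(F)$ is \emph{pure}: for every $\ell$, the Frobenius eigenvalues on $V_{y,\ell}$ at almost all places are algebraic numbers all of whose conjugates have absolute value $1$.

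\section{Heights in Hecke orbits}\label{heights}

In this section $(G,X)$ is any adjoint datum, $y\in S(F)$ is a pure point, and $\ell$ is any prime. We abbreviate $\rho=\rho_{y,\ell}$, $H=H_{y,\ell}$ and $Z=Z_y$.

\begin{theorem}\label{tate}
The group $H^\circ$ is reductive, and $\g_{\Q_\ell}^{H^\circ}=\Lie Z\otimes\Q_\ell$.
\end{theorem}

Fix a basis $e$ of $\omega_y^{-1}$. For each $\tau:F\to\overline\Q_\ell$, let $w_\tau\in\bigwedge^d\g_{\C_\ell}$ be its image under \eqref{HTline}, the twist being trivialized by a generator of $\Z_\ell(d)$. Let $\|\cdot\|$ be the norm on $\bigwedge^d\g_{\C_\ell}$ defined by our lattice.

\begin{lemma}\label{northcott}
Let $\Gamma\subset G(\Q_\ell)$ be a subset such that $g^{-1}\rho(\Gal_F)g\subset K_\ell$ for all $g\in\Gamma$. Suppose that $\prod_\tau\|g^{-1}w_\tau\|$ is bounded for $g\in\Gamma$. Then $\Gamma$ has finite image in $Z(\Q_\ell)\backslash G(\Q_\ell)/K_\ell$.
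\end{lemma}

\begin{proof}
Let $y_g$ be the image of $\tilde yg$ in $S$. The image of $\tilde y$ at level $K\cap gKg^{-1}$ is $F$-rational, and the two \'etale projections to $S$ send it to $y$ and $y_g$. So $y_g\in S(F)$, and $e$ is transported to a basis $e_g$ of $\omega_{y_g}^{-1}$.

We use the height $\sum_v[F_v:\Q_v]\log\|e_g\|_v$ attached to $\omega$. At finite places the norms come from a model of a toroidal compactification. At infinite places they come from the invariant metrics, since every conjugate of $S$ is a Shimura variety. These metrics have logarithmic singularities \cite{Mum}, and a power of the log canonical bundle descends to an ample bundle on the Baily--Borel compactification. By \cite[\S3]{Fal}, this height has the Northcott property on $S(F)$.

We compare $e_g$ with $e$ at each place. At infinite places their norms are equal. By \cite[Theorem 6.2]{BST}, all Hecke correspondences at $\ell$ extend to \'etale correspondences of integral models away from a fixed finite set of places. Enlarge this set to a finite set $T$, containing the places above $\ell$, outside which $y$ is integral and $e$ is a generator. Then $\|e_g\|_v=1$ for all finite $v\notin T$.

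At $v\in T$ we may use the Hodge--Tate norm, with a bounded error. If $v\nmid\ell$, the Hecke correspondence preserves the lattice defining this norm, so $e_g$ and $e$ have the same norm. If $v\mid\ell$ is induced by $\tau$, the lattice at $y_g$ is the translate by $g$ of the lattice at $y$, so $e_g$ has norm $\|g^{-1}w_\tau\|$.

Thus the points $y_g$ have bounded height, and there are finitely many of them. The stabilizer of $h$ in $G(\Q)$ is $Z(\Q)$, so $y_g=y_{g'}$ implies $g'\in Z(\Q_\ell)gK_\ell$.
\end{proof}

For a cocharacter $\lambda$ of $G_{\overline\Q_\ell}$, let $P_\lambda$ be the parabolic subgroup of elements $g$ for which $\lim_{t\to0}\lambda(t)g\lambda(t)^{-1}$ exists. Let $U_\lambda$ be its unipotent radical and $L_\lambda=Z_G(\lambda)$.

Suppose $H\subset P_\lambda$. Then $\mu_\tau=u_\tau\bar\mu_\tau u_\tau^{-1}$ with $u_\tau\in U_\lambda(\C_\ell)$ and $\bar\mu_\tau$ a cocharacter of $L_\lambda$. The vector $\bar w_\tau=u_\tau^{-1}w_\tau$ spans the top exterior power of the weight one space of $\bar\mu_\tau$. So $\lambda$ acts on it with some weight $m_\tau(\lambda)\in\Z$.

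\begin{lemma}\label{balance}
If $H\subset P_\lambda$, then $\sum_\tau m_\tau(\lambda)=0$.
\end{lemma}

\begin{proof}
The weight $1$ and $-1$ spaces of $\bar\mu_\tau$ are dual, so $2m_\tau(\lambda)=B(d\lambda,d\bar\mu_\tau)$. Let $\mathrm{gr}^j\g$ be the graded pieces of the filtration defined by $\lambda$, and consider the character $\psi=\prod_j\det(\mathrm{gr}^j\g)^j$ of $P_\lambda$. Then $\langle\psi,\mu_\tau\rangle=B(d\lambda,d\bar\mu_\tau)$.

Therefore $\psi\circ\rho$ is a Hodge--Tate character of $\Gal_F$ with weights $2m_\tau(\lambda)$. It comes from an algebraic Hecke character, which has weight $0$ because $y$ is pure. The entries of the infinity type of such a character sum to zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tate}]
We may enlarge $F$, so assume that $H$ is connected and contained in $M_y$.

Suppose that the unipotent radical of $H$ is nontrivial. By the Borel--Tits theorem there is a cocharacter $\lambda$ over $\Q_\ell$ such that $H\subset P_\lambda$ and this radical lies in $U_\lambda$. Put $g_n=\lambda(\ell)^{-n}$ for $n\ge0$. A small enough open subgroup $K'\subset P_\lambda(\Q_\ell)$ satisfies $g_n^{-1}K'g_n\subset K_\ell$ for all $n$. Enlarge $F$ so that $\rho$ takes values in $K'$. We have
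\[
g_n^{-1}w_\tau=\ell^{\,nm_\tau(\lambda)}\,(g_n^{-1}u_\tau g_n)\,\bar w_\tau,
\]
and $g_n^{-1}u_\tau g_n\to1$. By Lemma \ref{balance}, the set $\{g_n\}$ satisfies the hypothesis of Lemma \ref{northcott}.

So there is an $n_0$ such that $g_n\in Z(\Q_\ell)g_{n_0}K_\ell$ for infinitely many $n$. As $Z$ centralizes $\rho$, the corresponding homomorphisms $g_n^{-1}\rho g_n$ are $K_\ell$-conjugate to $g_{n_0}^{-1}\rho g_{n_0}$. By compactness of $K_\ell$, so is their limit, which is the projection of $\rho$ to $L_\lambda$. But this projection has a monodromy group of dimension less than $\dim H$. This contradiction shows that $H$ is reductive.

Now let $C=Z_G(H)^\circ$, a reductive group containing $Z^\circ_{\Q_\ell}$. It commutes with $\mu_\tau$, so it acts on $w_\tau$ by a character $\chi_\tau$. Lemma \ref{balance}, applied to all cocharacters of $C$, gives $\prod_\tau\chi_\tau=1$. Lemma \ref{northcott} therefore applies to $C(\Q_\ell)$, and shows that this group has bounded image in $(Z\backslash G)(\Q_\ell)$.

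Choose a totally real field $F_1$ such that $k=F_1\otimes\Q_\ell$ is a field which splits $C$. Apply the previous paragraph to the image of $y$ in a Shimura variety for $\Res_{F_1/\Q}G_{F_1}$. This point is pure, and the two centralizers are replaced by their restrictions of scalars. We find that $C(k)$ has bounded image in $(Z\backslash G)(k)$.

The variety $Z\backslash G$ is affine because $Z$ is reductive. A regular function on $\mathbb G_a$ or $\mathbb G_m$ which is bounded on $k$-points is constant. Since $C_k$ is generated by subgroups of these two kinds, $C\subset Z_{\Q_\ell}$.
\end{proof}

\section{Orbits of Frobenius centralizers}\label{orbits}

In this section $\bG$ is a simple adjoint group over an algebraically closed field of characteristic zero, and $\g$ denotes its Lie algebra. Let $\mathcal N$ be a set of conjugacy classes of nontrivial minuscule cocharacters, that is, a set of special nodes of the Dynkin diagram.

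\begin{definition}
The pair $(\bG,\mathcal N)$ is \emph{exceptional} if one of the following holds:
\begin{enumerate}
\item $\bG$ has type $E_6$ or $E_7$, and $\mathcal N\neq\emptyset$;
\item $\bG$ has type $D_n$ with $n\ge5$, and $\mathcal N$ contains the vector node and a spin node;
\item $\bG$ has type $D_4$, and $\mathcal N$ consists of all three special nodes.
\end{enumerate}
A subgroup of $\bG$ \emph{meets} $\mathcal N$ if it contains a cocharacter from every class in $\mathcal N$.
\end{definition}

Let $G_i$ be a geometric simple factor of a $\Q$-simple adjoint datum, and let $\mathcal N_i$ be the set of nontrivial components in $G_i$ of the Galois conjugates of $[\mu]$. By Deligne's classification \cite[2.3.7--2.3.10]{Del}, the datum is exceptional if and only if $(G_i,\mathcal N_i)$ is. By \S\ref{HT}, the image of $H_{y,\ell}$ in $G_i$ always meets $\mathcal N_i$.

Fix an exceptional pair $(\bG,\mathcal N)$ and a cocharacter $\mu$ whose class lies in $\mathcal N$. Let $\check D$ be its flag variety, and $\cF\in\check D$ the filtration defined by $\mu$. Let $c$ be the corresponding entry of the table in the introduction, so that $c=2$ for each node of $D_4$.

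\subsection{Simple subgroups}

\begin{lemma}\label{simple}
Let $H\subsetneq\bG$ be a connected almost simple subgroup which contains $\mu$ and meets $\mathcal N$. Then either $\bG$ has type $E_6$ and $H$ has type $A_2$ or $A_5$, or $\bG$ has type $E_7$ and $H$ has type $A_1$, $A_3$, $A_5$, $A_7$, $C_3$ or $D_6$. If $H$ has type $A_3$, then $\mu$ corresponds to an end node of $H$.
\end{lemma}

\begin{proof}
Suppose $\g=\mathfrak{so}(W)$. Then $\Lie H$ contains an element with eigenvalues $(1,0,\dots,0,-1)$ on $W$, and an element with eigenvalues $\pm\frac12$. The first is nonzero and traceless on each nontrivial irreducible constituent of $W$, so there is only one such constituent. The second shows that there is no trivial constituent. Thus $W$ is irreducible. By a theorem of Kostant \cite[Theorem 1.2]{Katz}, an irreducible semisimple subalgebra containing the first element is $\mathfrak{sl}(W)$, $\mathfrak{sp}(W)$ or $\mathfrak{so}(W)$. Hence $H=\bG$, contrary to assumption.

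So $\bG$ has type $E_6$ or $E_7$. In the minuscule representation attached to the node of $\mu$, the largest weight of $\mu$ is $4/3$ or $3/2$ respectively, and it has multiplicity one. As a cocharacter of $H$, $\mu$ is a minuscule fundamental coweight. Let $\varpi$ be the fundamental weight of $H$ at the same node. The top weight line is stable under the parabolic subgroup of $H$ defined by $\mu$, so its weight is $k\varpi$ for an integer $k\ge1$. Thus
\[
k\langle\varpi,\mu\rangle=4/3\quad\text{or}\quad3/2 .
\]
The number $\langle\varpi,\mu\rangle$ equals $ab/(a+b)$ for the $a$th node of $A_{a+b-1}$. It is $1$ for the vector nodes of $B_n$ and $D_n$, $n/2$ for $C_n$, $n/4$ for the spin nodes of $D_n$, and $4/3$ for $E_6$.

For $4/3$, the solutions with $H\neq\bG$ are $(a,b,k)=(1,2,2)$ and $(2,4,1)$, up to exchanging $a$ and $b$. For $3/2$, they are $(1,1,3)$, $(1,3,2)$, $(3,3,1)$ and $(2,6,1)$, together with $C_3$ and $D_6$.
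\end{proof}

\subsection{The dimension estimate}

\begin{lemma}\label{fixed}
If $s\in\bG$ is semisimple and $s\ne1$, then its fixed locus in $\check D$ has codimension at least $c$.
\end{lemma}

\begin{proof}
Choose a maximal torus containing $s$. Each component of the fixed locus contains a fixed point of this torus. So its dimension is the number of roots $\alpha$ with $\alpha(s)=1$ and $\langle\alpha,\mu'\rangle=1$, for some conjugate $\mu'$ of $\mu$ in the torus. Since $\bG$ is adjoint, the roots trivial on $s$ lie in a maximal proper closed subsystem. By Borel--de Siebenthal these subsystems are as follows:
\[
\begin{array}{ll}
D_n:& D_a\times D_b\ \ (a+b=n,\ D_1=\emptyset),\quad A_{n-1};\\
E_6:& D_5,\quad A_1\times A_5,\quad A_2^3;\\
E_7:& E_6,\quad A_7,\quad A_1\times D_6,\quad A_2\times A_5 .
\end{array}
\]
On each irreducible factor, $\mu'$ is trivial or minuscule. So the factor contributes at most $\lfloor(m+1)^2/4\rfloor$ roots in type $A_m$, and at most $10$, $15$, $16$ roots in types $D_5$, $D_6$, $E_6$. The total is at most $10$ in $E_6$ and at most $16$ in $E_7$.

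In $D_n$ the total is at most $\max(2n-4,n-1)=2n-4$ for the vector node. By triality this covers all nodes of $D_4$. For a spin node with $n\ge5$, it is at most $\max\bigl(\binom{n-1}2,\lfloor n^2/4\rfloor\bigr)=\binom{n-1}2$.
\end{proof}

\begin{definition}
A subgroup $H\subset\bG$ is \emph{small} if it is simple and adjoint, $\g^H\ne0$, and the types of $(\bG,H)$ are $(E_6,A_2)$, $(E_7,A_1)$, $(E_7,A_3)$ or $(E_7,C_3)$.
\end{definition}

\begin{proposition}\label{orbit}
Let $H\subset\bG$ be a connected reductive subgroup which contains $\mu$ and meets $\mathcal N$. Let $T$ be any maximal torus of $H$. Then either $H$ is small, or $Z_\bG(T)\cdot\cF$ has codimension at least $c$ in $\check D$.
\end{proposition}

\begin{proof}
Suppose that $H$ has nontrivial center, or has a simple factor commuting with $\mu$. Then some element $s\ne1$ of $T$ commutes with $\mu$. This element fixes $\cF$ and commutes with $Z_\bG(T)$, so it fixes the orbit pointwise. Lemma \ref{fixed} then gives the bound.

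We may therefore assume that $H$ is adjoint and that $\mu$ is nontrivial in each of its simple factors. We claim that $H$ is simple. Suppose instead that $H=H'\times H''$ with both factors nontrivial. In a nontrivial representation of either factor, the weights of $\mu$ are integers with sum zero, not all zero. Since all weights on $\g$ are at most $1$, no irreducible constituent of $\g$ is nontrivial for both factors.

Write $\g=\g^H\oplus W'\oplus W''$, where $W'$ and $W''$ are the sums of the constituents which are nontrivial for $H'$ and $H''$ respectively. Every constituent of $W'\otimes W''$ is nontrivial for both factors, so $[W',W'']=0$. The subalgebra generated by $W'$ is then a nonzero ideal of $\g$ which commutes with $W''\neq0$. This is impossible, and the claim follows.

If $H=\bG$, the orbit has dimension at most the rank of $\bG$, which is at most $\dim\check D-c$ in every case. Otherwise $H$ is listed in Lemma \ref{simple}. If $H$ has rank at least $5$, then $Z_\bG(T)$ is a Levi subgroup of semisimple rank at most $1$ in $E_6$, or at most $2$ in $E_7$. Its dimension is at most $8$ or $13$ respectively, which suffices.

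It remains to check that $\g^H\ne0$ in the other four cases. The nontrivial irreducible representations of the adjoint group $H$ whose $\mu$-weights lie in $\{-1,0,1\}$ have the following dimensions:
\[
A_2:\ 8;\qquad A_1:\ 3;\qquad A_3:\ 15,\,20;\qquad C_3:\ 21,\,14 .
\]
Since $8\nmid78$, $3\nmid133$ and $5\nmid133$, there is a trivial constituent in the first three cases. For $C_3$, the weight one spaces of the two representations have dimensions $6$ and $3$. If $\g^H=0$, their multiplicities would satisfy $21a+14b=133$ and $6a+3b=27$, which forces $a=-1$.
\end{proof}

\section{Points with small monodromy}\label{smallsec}

We return to an exceptional datum $(G,X)$ and to the notation of Section \ref{setup}.

\begin{proposition}\label{small}
Let $x\in S(F)$ be a point for which all the groups $H_{x,\ell}$ are connected. Suppose that for some prime $p$, the image $H_i$ of $H_{x,p}$ in a simple factor $G_i$ of $G_{\C_p}$ is small. Then the set
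\[
\Sigma_x=\{y\in S(F): V_{y,\ell}\cong V_{x,\ell}\text{ as $\Gal_F$-modules for all }\ell\}
\]
lies in a closed subvariety of $S_\C$ which contains no Hodge generic point.
\end{proposition}

Put $M=M_x$ and $r=\dim Z_x$. By Theorem \ref{tate} and smallness, $r>0$. We need two lemmas, under the hypotheses of the proposition.

\begin{lemma}\label{abelian}
The groups $M$ and $H_{x,\ell}$ are semisimple, and the datum attached to $M^\ad$ is of abelian type.
\end{lemma}

\begin{proof}
We may enlarge $F$ so that $x$ comes from an $F$-point of a Shimura variety for $M$. Let $L\supset H_i$ be the image of $M_{\C_p}$ in $G_i$.

A character of $L$ is trivial on $H_i$, hence on all the cocharacters $\mu_\tau$. These represent all Galois conjugates of the Hodge class of cocharacters of $M$, and these conjugacy classes generate $M$. So $L$ has no nontrivial character, and the connected center of $M$ maps trivially to $G_i$. The connected center is defined over $\Q$, and $\Gal_\Q$ permutes the simple factors of $G$ transitively. Hence $M$ is semisimple. By Theorem \ref{tate}, the center of $\Lie H_{x,\ell}$ lies in $(\Lie Z_x\cap\Lie M)\otimes\Q_\ell=0$.

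Suppose that a $\Q$-simple factor of $M^\ad$ is exceptional. By the same transitivity, one of its geometric simple factors $L'$ is a quotient of $L$. The image of $H_i$ in $L'$ meets the corresponding set of nodes. In particular it is nontrivial, so it has the same type as $H_i$. Lemma \ref{simple}, applied to $L'$, shows that $L'$ has type $E_6$ if $H_i$ has type $A_2$, and type $E_7$ otherwise.

Thus $L'$ has the same type as $G_i$, and $L=G_i$. By Theorem \ref{tate}, $(\Lie G_i)^{H_i}=(\Lie G_i)^L=0$. This contradicts smallness.
\end{proof}

\begin{lemma}\label{modl}
For all large $\ell$, the trivial representation of $\Gal_F$ occurs exactly $r$ times as a composition factor of $\V_{x,\ell}/\ell$.
\end{lemma}

\begin{proof}
It occurs at least $r$ times by Theorem \ref{tate}. To prove the upper bound we may enlarge $F$.

By Lemma \ref{abelian} and \cite[2.3.10]{Del}, the datum attached to $M^\ad$ is the adjoint of a datum of Hodge type. By real approximation we may assume that the homomorphism $h$ defining $x$ lifts to this datum. This gives an abelian variety $A$ over $F$ whose Mumford--Tate group has adjoint group $M^\ad$. By functoriality of canonical models, after enlarging $F$ the representations $\rho_A$ and $\rho_x$ have the same projection to $M^\ad(\A_f)$, and the monodromy groups of $A$ are connected.

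We use the following theorem of Wintenberger \cite{Win}; see also \cite[Theorem 1.2(c),(d)]{Zyw}. For large $\ell$, the Zariski closure $\mathcal G_\ell$ of the Galois image in $\GL(T_\ell A)$ is reductive over $\Z_\ell$, and the Galois image contains the commutator subgroup of $\mathcal G_\ell(\Z_\ell)$.

Let $\cH$ be the simply connected cover of the derived group of $\mathcal G_\ell$. The map $\cH_{\Q_\ell}\to M^\ad_{\Q_\ell}$ lifts to $M_{\Q_\ell}$. The image of the lift is $H_{x,\ell}$, because $H_{x,\ell}$ is connected and semisimple. For large $\ell$ the group $\cH(\Z_\ell)$ is topologically perfect, so its image in $M^\ad(\Q_\ell)$ lies in the Galois image. Taking commutators once more removes the central ambiguity, and shows that its image in $M(\Q_\ell)$ lies in $\rho_{x,\ell}(\Gal_F)$.

It is therefore enough to count the trivial composition factors of $\V_{x,\ell}/\ell$ under $\cH(\Z_\ell)$. The algebraic representation $\g_{\overline\Q_\ell}$ of $\cH$ has exactly $r$ trivial constituents. Its dimension does not depend on $\ell$, so its highest weights are bounded independently of $\ell$. For large $\ell$, each nontrivial constituent therefore has irreducible reduction, with nonzero restricted highest weight. By Steinberg's restriction theorem, this reduction is irreducible and nontrivial on $\cH(\mathbb F_\ell)$. The lemma follows from the Brauer--Nesbitt theorem.
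\end{proof}

\begin{proof}[Proof of Proposition \ref{small}]
For $y\in\Sigma_x$, let $\pi_y$ be the $B$-orthogonal projector of $\V_y\otimes\Q$ onto its Hodge classes. The groups $H_{y,\ell}$ are connected, since they are isomorphic to the $H_{x,\ell}$. So by Theorem \ref{tate}, $\pi_y\otimes\Q_\ell$ is the equivariant projector of $V_{y,\ell}$ onto its Galois invariants. We bound the denominator of $\pi_y$ independently of $y$.

The representation $V_{x,\ell}$ is semisimple, so its projector onto the invariants is the image of an element of the group algebra $\Q_\ell[\Gal_F]$. The same element gives $\pi_y\otimes\Q_\ell$ for all $y\in\Sigma_x$. This bounds the denominator at each fixed $\ell$.

Now let $\ell$ be large as in Lemma \ref{modl}. Let $\Lambda_0$ and $\Lambda_1$ be the intersections of $\V_{y,\ell}$ with the image and kernel of $\pi_y$. Then
\[
\pi_y\V_{y,\ell}/\Lambda_0\;\cong\;\V_{y,\ell}/(\Lambda_0\oplus\Lambda_1)\;\cong\;(1-\pi_y)\V_{y,\ell}/\Lambda_1 .
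\]
Galois acts trivially on the left-hand module. By Lemma \ref{modl} and Brauer--Nesbitt, the right-hand module has no trivial composition factor. So all three vanish, and $\pi_y$ is integral at $\ell$.

It follows that the sum of the lattice of Hodge classes and its orthogonal complement has bounded index in $\V_y$. Hence the lattice of Hodge classes has bounded discriminant. It has rank $r>0$, and $B$ is definite on it. By Minkowski's theorem it contains a vector $\xi\neq0$ with $|B(\xi,\xi)|\le C$, where $C$ is independent of $y$.

By the theorem of Cattani, Deligne and Kaplan \cite{CDK}, the points carrying such a Hodge class form a closed algebraic subset of $S_\C$. None of them is Hodge generic, because $\g^G=0$.
\end{proof}

\section{Non-density of integral points}\label{proofs}

\subsection{The $p$-adic period map}
Let $(G,X)$ be exceptional, and let $Y\subset S_F$ be geometrically irreducible, Hodge generic, and of positive dimension. Let $v$ be a place with $F_v=\Q_p$ and $p\nmid2N$. Fix $x\in\sS(\Z_p)$, and let $\Delta$ be the closed polydisc of radius $|p|$ around $x$. Its $\Q_p$-points are the points of $\sS(\Z_p)$ congruent to $x$.

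Parallel transport identifies the fibers of $V_\dR$ over $\Delta$ with $D_\cris(V_{x,p})$. By \S\ref{compat}, at $\Q_p$-points this identification respects Frobenius and the Lie bracket. Transporting the Hodge filtration defines an analytic map $\Phi:\Delta\to\check D$, where $\check D$ now denotes the $d$-dimensional flag variety of $G$.

The next lemma is the argument of \cite[\S9]{LV} in our setting.

\begin{lemma}\label{AS}
Let $W\subset\check D_{\C_p}$ be a closed subvariety of codimension at least $\dim Y$. Then the points $y\in Y(F)\cap\Delta$ with $\Phi(y)\in W$ are not Zariski dense in $Y$.
\end{lemma}

\begin{proof}
The affinoid $\mathcal A=Y^{\mathrm{an}}\cap\Phi^{-1}(W)$ over $\C_p$ has finitely many irreducible components. If the lemma fails, one component $\mathcal A_0$ contains a Zariski dense subset of $Y(F)$. Let $y_0$ be a point of this subset.

Choose an isomorphism $\C_p\cong\C$ over $F$. The formal germs at $y_0$ of the $p$-adic and complex period maps are both computed from the formal horizontal sections of $V_\dR$. So they agree up to an isomorphism of flag varieties. The completion of $\mathcal A$ at $y_0$ is therefore the completion of a complex analytic germ $\mathcal A'=Y\cap\Phi_\C^{-1}(W')$, where $W'$ is algebraic and $\dim W'=\dim W$.

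By the Ax--Schanuel theorem \cite[Theorem 1.1]{MPT}, a component of $\mathcal A'$ of dimension greater than $\dim Y+\dim W-d$ lies in a proper weakly special subvariety. This number is at most $0$, so the conclusion applies to every component of positive dimension. As $G$ is $\Q$-simple, no proper weakly special subvariety contains $Y$.

Hence some nonzero rational function on $Y$, regular at $y_0$, vanishes on $\mathcal A'$. A power of it vanishes on the completion of $\mathcal A$ at $y_0$, and therefore on $\mathcal A_0$. This contradicts the density of $\mathcal A_0$ in $Y$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Suppose that $\Sigma\subset Y(F)$ is integral and Zariski dense. After enlarging $N$, we have $\Sigma\subset\sS(\cO_F[1/N])$. Whenever we partition $\Sigma$ into finitely many subsets, we may replace it by one which is still dense.

\medskip\noindent\emph{Fixing the Galois representations.}
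Fix a prime $\ell_0$. The representations $V_{y,\ell_0}$ for $y\in\Sigma$ are unramified outside $N\ell_0$, and they are semisimple by Theorem \ref{tate}. By Faltings' lemma (the proof of \cite[Satz 5]{Fal}), they are determined by their Frobenius traces at a fixed finite set of places not dividing $N\ell_0$. Each of these traces depends only on the reduction of $y$ at the place in question.

So we may assume that all the $V_{y,\ell_0}$ are isomorphic. By compatibility, Chebotarev and semisimplicity, the same then holds for every $\ell$. The kernel of $\Gal_F\to\pi_0(H_{y,\ell})$ is independent of $\ell$, by a theorem of Serre \cite[Proposition 6.14]{LP}. After enlarging $F$, we may thus assume that all the $H_{y,\ell}$ are connected.

\medskip\noindent\emph{Choosing the prime.}
Let $m_\ell$ be the dimension of the centralizer in $\g$ of a maximal torus of $H_{y,\ell}$. On a dense open subset of $H_{y,\ell}$, the eigenvalue $1$ has multiplicity exactly $m_\ell$ on $\g$. By Chebotarev, this holds for Frobenius at a set of places of density one. By compatibility, $m=m_\ell$ is independent of $\ell$.

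Choose a place $v$ at which the multiplicity is $m$, with $F_v=\Q_p$ and $p\nmid2N$. We may assume that all points of $\Sigma$ are congruent modulo $v$. The homomorphisms $\rho_{y,p}$ are conjugate in $\GL(\g)$, so they fall into finitely many classes under $G(\overline\Q_p)$-conjugacy, by Richardson's tangent space argument \cite{Ric,Slo}. We may assume that there is only one class. Fix $x\in\Sigma$ and put $H=H_{x,p}$.

\medskip\noindent\emph{Bounding the periods.}
The functor $D_\cris$ at $v$ is a fiber functor on representations of $H$. It carries a tensor automorphism $\varphi$ and an exact tensor filtration. Over $\C_p$ it is isomorphic to the standard fiber functor. This identifies $D_\cris(V_{x,p})\otimes\C_p$ with $\g_{\C_p}$ in such a way that $\varphi\in H(\C_p)$, and $\cF=\Phi(x)$ is the filtration defined by a cocharacter $\mu$ of $H$. The class of $\mu$ is the Galois conjugate of $[\mu]$ determined by $v$.

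Let $T$ be a maximal torus of $H_{\C_p}$ containing the semisimple part $\varphi_s$ of $\varphi$. By \S\ref{compat}(2) and the choice of $v$, both $Z_G(T)$ and $Z_G(\varphi_s)$ have dimension $m$. Hence $Z_G(\varphi_s)^\circ=Z_G(T)$. Let $J$ be the group of Lie algebra automorphisms of $\g_{\C_p}$ which commute with $\varphi$. Then
\[
J^\circ\subset Z_G(T)=\prod_iZ_{G_i}(T_i),
\]
where $T_i\subset H_i$ are the images of $T\subset H$ in the simple factors $G_i$ of $G_{\C_p}$.

For $y\in\Sigma$, the conjugacy of $\rho_{y,p}$ and $\rho_{x,p}$ gives an isomorphism of their crystalline realizations over $\C_p$, respecting Frobenius, bracket and filtration. Comparing it with parallel transport shows that $\Phi(y)\in J\cdot\cF$. Let $W$ be the Zariski closure of $(J\cdot\cF)\cap\check D$. Since $J$ has finitely many components, $\dim W\le\dim Z_G(T)\cdot\cF$.

If some $H_i$ is small, then Proposition \ref{small} shows that $Y$ is not Hodge generic, a contradiction. Otherwise we apply Proposition \ref{orbit} to every factor in which $\mu$ is nontrivial. Galois conjugation preserves the number of these factors and the constants attached to them. So $W$ has codimension at least $c(G,X)\ge\dim Y$. This contradicts Lemma \ref{AS}.\qed

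\subsection{Proof of Theorem \ref{surfaces}}
Suppose there is an infinite integral subset. Replacing $Y$ by a component of its Zariski closure, we may assume that $Y$ is geometrically irreducible of dimension $1$ or $2$ and has a dense integral subset.

Let $(G',X')$ be the Shimura subdatum defined by the generic Mumford--Tate group on $Y$. After a Hecke translation and a shrinking of the level, a component $Y'$ of the preimage of $Y$ lies in a Shimura variety for $(G',X')$ which is embedded as a closed subvariety \cite[1.15]{Del71}. By Chevalley--Weil, $Y'$ has a dense integral subset over some number field.

At small enough level, this Shimura variety maps with finite fibers to a product of Shimura varieties of neat level, one for each $\Q$-simple factor of $(G')^\ad$. For some factor, the closure $Y''$ of the image of $Y'$ has dimension $1$ or $2$. It is Hodge generic and has a dense integral subset.

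If this factor is of abelian type, we contradict Faltings' theorem \cite{Fal,Ull}. If it is exceptional, we contradict Theorem \ref{main}, because the constant there is always at least $2$.\qed

\end{document}
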